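# The rank-two Riemann–Hilbert problem with prescribed bundle on a variable Riemann surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** Prescribe a rank-two holomorphic bundle on each Riemann surface in an open subset of Teichmüller space, varying holomorphically. We prove that if these bundles carry irreducible connections at all, then every non-elementary representation of the correct topological type is, after a change of marking, the monodromy of a connection on one of them. The Gallo–Kapovich–Marden existence theorem for projective structures is a special case. The case of the trivial bundle determines the image of Ghys's Riemann–Hilbert map: an irreducible representation is the monodromy of a holomorphic $\mathfrak{sl}_2$-system if and only if it is non-elementary. Consequently every quotient of $\mathrm{SL}_2(\mathbb C)$ by a lattice contains compact curves of every geometric genus $g\ge2$.

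## 1. Introduction

Let $S$ be a closed oriented surface of genus $g\ge 2$, with fundamental group $\pi$, mapping class group $\mathrm{Mod}$ and Teichmüller space $\mathcal T$. Write $X_u$ for the marked Riemann surface $u\in\mathcal T$. A representation of $\pi$ in $\mathrm{SL}_2(\mathbb C)$ or $\mathrm{PSL}_2(\mathbb C)$ is *non-elementary* if it preserves no point of $\mathbb H^3$ and no point or pair of points of $\mathbb P^1$. It is *irreducible* if it fixes no point of $\mathbb P^1$.

The irreducible holomorphic connections on a fixed $\mathbb P^1$-bundle, when they exist, depend on $3g-3$ parameters up to isomorphism. Varying the complex structure gives $6g-6$ parameters, the dimension of the space of representations. This kind of count goes back to Poincaré. It suggests that one can prescribe both the bundle and the monodromy if the complex structure is left free.

### Previous results

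The problem has been studied mainly for two bundles.

*The bundle of a projective structure.* Gallo, Kapovich and Marden [GKM] proved that every non-elementary representation in $\mathrm{PSL}_2(\mathbb C)$ is the monodromy of a projective structure, with one simple branch point if it does not lift to $\mathrm{SL}_2(\mathbb C)$. In the liftable case, Baba and Gupta [BG] showed that the underlying Riemann surfaces are dense in the moduli space $\mathcal M_g$.

*The trivial bundle.* A connection is now an *$\mathfrak{sl}_2$-system* $dY=AY$, with $A\in\mathfrak{sl}_2(\mathbb C)\otimes H^0(X,K)$. Ghys asked which monodromies occur; see [CDHL]. His motivation was the existence of curves of genus at least two in compact quotients $\mathrm{SL}_2(\mathbb C)/\Gamma$ [Gh, HW]. The local behaviour of the monodromy map was studied in [CDHL, BD, MT]. Biswas, Dumitrescu, Heller and Heller constructed examples with Fuchsian monodromy [BDHH1] and with monodromy in certain cocompact lattices [BDHH2].

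The strongest result I know is that of Lin and Marković [LM]: every *discrete faithful* representation occurs, on a dense subset of $\mathcal M_g$. Using the surface subgroups of Kahn and Marković, they deduce that every compact quotient receives non-constant holomorphic maps from curves of all *sufficiently large* genera.

### New results

Throughout, "connection" means holomorphic connection unless stated otherwise. For $\rho:\pi\to\mathrm{PSL}_2(\mathbb C)$, put $\varepsilon(\rho)=1$ if $\rho$ lifts to $\mathrm{SL}_2(\mathbb C)$, and $\varepsilon(\rho)=-1$ otherwise. The monodromy of a connection on $\mathbb P(E)$ has $\varepsilon=(-1)^{\deg E}$ [GKM, §11].

**Theorem A.** *Let $U\subset\mathcal T$ be a connected open set, and let $\mathcal E=(E_u)_{u\in U}$ be a rank-two holomorphic vector bundle on the universal curve over $U$. Suppose that $\mathbb P(E_u)$ has an irreducible connection for a dense set of $u\in U$.*

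*Let $\rho:\pi\to\mathrm{PSL}_2(\mathbb C)$ be any non-elementary representation with $\varepsilon(\rho)=(-1)^{\deg E_u}$. Then for a dense set of $u\in U$, the bundle $\mathbb P(E_u)$ has a connection with monodromy conjugate to $\rho\circ\varphi$ for some $\varphi\in\mathrm{Mod}$.*

*If $\det\mathcal E$ is trivial, the same holds for $\mathrm{SL}_2(\mathbb C)$-connections on $E_u$ and every non-elementary $\rho:\pi\to\mathrm{SL}_2(\mathbb C)$.*

The hypothesis on $\mathcal E$ is clearly necessary. No stability or genericity is assumed, and $\rho$ need be neither discrete nor faithful.

**Theorem B.** *An irreducible representation $\rho:\pi\to\mathrm{SL}_2(\mathbb C)$ is the monodromy of an $\mathfrak{sl}_2$-system for some complex structure on $S$ if and only if it is non-elementary. These complex structures then have dense image in $\mathcal M_g$.*

*The remaining points of the character variety attained by $\mathfrak{sl}_2$-systems are the trivial character and the characters $\xi\oplus\xi^{-1}$ with $\xi:\pi\to\mathbb C^*$ non-unitary.*

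**Corollary C.** *Let $\Gamma\subset\mathrm{SL}_2(\mathbb C)$ be a non-elementary discrete subgroup and $M=\mathrm{SL}_2(\mathbb C)/\Gamma$.*

1. *For every $g\ge2$, $M$ contains irreducible compact curves of geometric genus $g$, and their normalizations are dense in $\mathcal M_g$.*
2. *If $\Gamma$ is a torsion-free cocompact lattice, every continuous map $S\to M$ is homotopic to a map that is holomorphic for some complex structure on $S$.*

**Corollary D.** *Let $\rho:\pi\to\mathrm{SL}_2(\mathbb C)$ be non-elementary, and let $E_\rho(u)$ be its flat bundle on $X_u$. The pairs $(X_u,E_\rho(u))$ with $E_\rho(u)$ stable are dense, in the classical topology, in the moduli space of pairs (curve of genus $g$, stable rank-two bundle with trivial determinant).*

Theorem A also contains the existence theorem of [GKM] and the density theorem of [BG]. In the non-liftable case it allows the branch point to be prescribed (§7).

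### Method

The overall plan is that of [LM]: move $\rho$ towards infinity by mapping classes, and show that monodromies cover a region at infinity. There are three steps.

First, the orbit of every non-elementary representation accumulates on every measured foliation (§3). This uses the pants decomposition of [GKM]. It is the step at which [LM] need discreteness and faithfulness.

Second, near a generic foliation the character variety is parametrized by a single branch over logarithmic trace coordinates. Leading-order WKB estimates then give exact solutions (§§4–5). This replaces the non-abelian Hodge theory and the Hitchin metric estimates of [LM]. It uses the strict valuations of Marché and Simon [MS].

Third, every family as in Theorem A carries large connections whose asymptotics fill an open set of quadratic differentials (§6). The usual families $\nabla+t\psi$ do not suffice. For example, on the bundle of a projective structure $\det\psi$ is always the square of an abelian differential. We instead compactify the space of connections and count sections.

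## 2. Conventions and quoted facts

Put $d=6g-6$. Simple closed curves are essential and taken up to isotopy. A *multicurve* is a disjoint union of such curves, possibly empty and possibly with parallel components.

**(F1)** [GKM, §1.7 and §§3–5]. If $\rho:\pi\to\mathrm{PSL}_2(\mathbb C)$ is non-elementary, then $S$ has a pants decomposition such that $\rho$ maps each pants group isomorphically onto a rank-two Schottky group.

**(F2)** [FLP]. The space $\mathcal{MF}$ of measured foliations, including $0$, is homeomorphic to $\mathbb R^d$ and contains the weighted multicurves. The intersection number $i(\cdot,\cdot)$ is continuous, symmetric and homogeneous. There is a finite set $\mathcal C_0$ of simple closed curves whose intersection numbers determine a measured foliation. The action of $\mathrm{Mod}$ on $\mathbb P\mathcal{MF}$ is minimal. Under iteration of a pseudo-Anosov class, every simple closed curve converges projectively to its attracting foliation.

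**(F3)** [HM, Ve]. For a holomorphic quadratic differential $q$, let $\Lambda(q)$ be its vertical foliation, with measure $|\mathrm{Re}\sqrt q|$. The map $\Lambda$ is continuous, and it is a homeomorphism from each $H^0(X_u,K^2)$ onto $\mathcal{MF}$. Hence it is open.

Let $\mathcal Q\to\mathcal T$ be the $d$-dimensional complex manifold of differentials with simple zeros. The anti-invariant first homology of the double cover defined by $\sqrt q$ has rank $d$. The periods of $\sqrt q$ over an integral basis of it are local holomorphic coordinates on $\mathcal Q$.

**(F4)** For $\varepsilon=\pm1$ let
$$\mathcal X^\varepsilon=\Big\{(A_j,B_j)\in\mathrm{SL}_2(\mathbb C)^{2g}:\ \prod[A_j,B_j]=\varepsilon I\Big\}/\!\!/\,\mathrm{SL}_2(\mathbb C).$$
This is an irreducible affine variety of dimension $d$ [RBC, Hi]. An irreducible representation is determined up to conjugacy by its point in $\mathcal X^\varepsilon$.

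We regard points of $\mathcal X^\varepsilon$ as characters of the once-punctured surface, and let mapping classes act through representatives fixing the puncture. A closed curve $\gamma\subset S$ defines a regular function $\mathrm{tr}_\gamma$ up to sign. The sign plays no role. For a multicurve $m$, let $\mathrm{tr}_m$ be the product of the traces of its components.

The functions $\mathrm{tr}_m$ span $\mathbb C[\mathcal X^\varepsilon]$. Indeed, multicurves span the character ring of the punctured surface [PS], and this ring surjects onto $\mathbb C[\mathcal X^\varepsilon]$. There, peripheral curves have constant trace, and sliding a strand across the puncture multiplies a trace by $\varepsilon$.

From now on we fix $\varepsilon$ and write $\mathcal X=\mathcal X^\varepsilon$.

**Definition.** Let $t_n\to+\infty$. A sequence $\chi_n\in\mathcal X$ *converges to $\lambda\in\mathcal{MF}$ at scale $t_n$* if, for every simple closed curve $\gamma$,
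$$t_n^{-1}\log^+|\mathrm{tr}_\gamma(\chi_n)|\longrightarrow i(\lambda,\gamma).$$

## 3. Orbits at infinity

**Lemma 1.** *Let $\chi\in\mathcal X$ be non-elementary. For every $\lambda\in\mathcal{MF}$ there are $\varphi_n\in\mathrm{Mod}$ and $t_n\to\infty$ such that $\chi\circ\varphi_n$ converges to $\lambda$ at scale $t_n$.*

*Proof.* The set of such $\lambda$ is a $\mathrm{Mod}$-invariant cone. It is closed, by a diagonal argument over the countably many curves. By minimality it suffices to find one nonzero element of it.

Take the pants curves $\alpha_1,\dots,\alpha_{3g-3}$ given by (F1). Their holonomies are loxodromic, with spectral radii $e^{l_1},\dots,e^{l_{3g-3}}>1$. Let $\varphi$ be the product of the Dehn twists about these curves. We show that $\chi\circ\varphi^n$ converges to $\lambda_0=\sum l_j\alpha_j$ at scale $n$.

Put a simple closed curve $\gamma$ in minimal position with the pants curves. If there are no crossings, its trace is constant in $n$ and $i(\lambda_0,\gamma)=0$. Otherwise number the crossings cyclically $1,\dots,k$. The holonomy of $\varphi^n\gamma$ is
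$$G_kA_k^n\cdots G_1A_1^n.$$
Here $A_j$ is the holonomy around the suitably oriented pants curve, based at the $j$th crossing, and $G_j$ is parallel transport along $\gamma$ to the next crossing.

Write $A_j^n=\mu_j^n(\Pi_j+o(1))$, where $|\mu_j|>1$ and $\Pi_j$ projects onto the expanding eigenline along the contracting one. The trace is then
$$(\mu_1\cdots\mu_k)^n\big(\mathrm{tr}(G_k\Pi_k\cdots G_1\Pi_1)+o(1)\big).$$
The leading coefficient is nonzero provided that $G_j(\mathrm{im}\,\Pi_j)\neq\ker\Pi_{j+1}$ for all $j$.

The $j$th arc of $\gamma$ is essential in its pair of pants $P$. Its lift therefore joins two distinct boundary lines of the universal cover of $P$, and their stabilizers generate a non-abelian free group. By (F1), $A_j$ and $G_j^{-1}A_{j+1}G_j$ generate a non-abelian free group in $\mathrm{PSL}_2(\mathbb C)$. They cannot have a common eigenline, since the stabilizer of a line is solvable.

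So the leading coefficient is nonzero, and the growth rate is $\sum_j\log|\mu_j|=i(\lambda_0,\gamma)$. ∎

## 4. The character variety near a generic foliation

Following [MS], call $\lambda\in\mathcal{MF}$ *strict* if the numbers $i(\lambda,m)$ are pairwise distinct as $m$ ranges over all multicurves. In particular $i(\lambda,m)>0$ for $m\neq\emptyset$. The next lemma is a version of their results.

**Lemma 2.** *(a) Strict foliations form a dense $G_\delta$ subset of $\mathcal{MF}$.*

*(b) Let $\lambda$ be strict and $0\ne f\in\mathbb C[\mathcal X]$. There is $v(f)\in\mathbb R$ such that $t_n^{-1}\log|f(\chi_n)|\to v(f)$ whenever $\chi_n$ converges to $\lambda$ at scale $t_n$.*

*Proof.* (a) Suppose $i(\cdot,m)=i(\cdot,m')$ on a nonempty open set, and hence on an open cone. By minimality this cone contains the attracting foliation of a pseudo-Anosov class $\psi$. So it contains $\psi^n(\mathcal C_0)$ for large $n$. By (F2), $\psi^{-n}m=\psi^{-n}m'$, so $m=m'$. Now apply Baire's theorem.

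(b) Write $f=\sum c_m\mathrm{tr}_m$. The unique term with $c_m\ne0$ that maximizes $i(\lambda,m)$ dominates the other terms exponentially. ∎

**Proposition 3.** *Let $\lambda$ be strict and a limit of some sequence in $\mathcal X$. Let $\gamma_1,\dots,\gamma_d$ be simple closed curves such that the entries of $\ell=(i(\lambda,\gamma_j))_j$ are linearly independent over $\mathbb Q$. Put*
$$T=(\mathrm{tr}_{\gamma_1},\dots,\mathrm{tr}_{\gamma_d}):\mathcal X\to\mathbb C^d.$$
*Then there are $\delta>0$, $r_0\ge1$ and a holomorphic map*
$$\Psi:\Omega=\{w\in\mathbb C^d:\ \mathrm{Re}\,w=rx\text{ for some }r>r_0,\ |x-\ell|<\delta\}\longrightarrow\mathcal X$$
*with the following properties, where $e^w=(e^{w_1},\dots,e^{w_d})$.*

1. *$T$ is a finite unramified covering over $\exp\Omega$, and $T(\Psi(w))=e^w$.*
2. *If $\chi_n$ converges to $\lambda$ at scale $t_n$, then for large $n$ we have $\chi_n=\Psi(w_n)$ with $w_n/t_n\to\ell$.*

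*Proof.* **The branches.** By rational independence, each nonzero polynomial in $d$ variables has a unique monomial $T^\nu$ maximizing $\langle\nu,\ell\rangle$. That monomial dominates along any sequence converging to $\lambda$. So $T$ is dominant, and therefore generically finite.

Choose a primitive element $h\in\mathbb C[\mathcal X]$ of $\mathbb C(\mathcal X)/\mathbb C(T)$. After multiplying $h$ by a polynomial in $T$, we may assume that its monic minimal polynomial $P(T,Y)$ has coefficients in $\mathbb C[T]$. Let $N$ be its degree. There is a nonzero $\Delta\in\mathbb C[T]$, divisible by the discriminant of $P$, such that $(T,h)$ identifies $\{\Delta(T)\ne0\}\subset\mathcal X$ with $\{P=0,\ \Delta\neq0\}$.

Choose $\delta$ small and $r_0$ large, so that on $\exp\Omega$ both $\Delta$ and the discriminant differ from their dominant monomials by a relative error of at most $1/2$. Then $T$ is an unramified covering over $\exp\Omega$.

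The tube $\Omega$ is convex. So the roots of $P(e^w,Y)$ are holomorphic functions $h_1,\dots,h_N$ on $\Omega$, and they define holomorphic maps $\Psi_1,\dots,\Psi_N:\Omega\to\mathcal X$ enumerating $T^{-1}(e^w)$. Translation by $2\pi i\mathbb Z^d$ permutes these branches. The upper bounds on the coefficients of $P$ and the lower bound on its discriminant give $K_0>0$ such that
$$|h_k(w)|\le e^{K_0r},\qquad |h_k(w)-h_l(w)|\ge e^{-K_0r}\quad(k\ne l)\tag{1}$$
whenever $\mathrm{Re}\,w=rx$ as in the definition of $\Omega$.

**Approximation.** Let $a$ be holomorphic and $2\pi i\mathbb Z^d$-periodic on $\Omega$, with $|a|\le e^{K_1r}$. Expand $a=\sum_{\nu\in\mathbb Z^d}a_\nu e^{\langle\nu,w\rangle}$. Suppose $\mathrm{Re}\,w=rx$ with $|x-\ell|<\delta/2$. For $\nu\neq0$, Cauchy's estimate on the torus with real part $r(x+\delta\nu/(2|\nu|))$ gives
$$|a_\nu e^{\langle\nu,w\rangle}|\le e^{r(K_1-\delta|\nu|/2)}.$$
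Hence, for every $R$, some Laurent polynomial in $e^w$ approximates $a$ to within $e^{-Rr}$ at all such $w$.

**Only one orbit of branches occurs.** If $\chi_n$ converges to $\lambda$ at scale $t_n$, then for large $n$ we have $\chi_n=\Psi_{k_n}(w_n)$ with $\mathrm{Re}\,w_n/t_n\to\ell$. Suppose there are two such sequences,
$$\chi_n=\Psi_k(w_n),\qquad\chi'_n=\Psi_{k'}(w'_n),$$
with scales $t_n$ and $t_n'$, where $k'$ is not in the translation orbit $O$ of $k$.

The polynomial $\prod_{l\in O}(Y-h_l(w))$ has periodic coefficients. Fix $R>2NK_0$, and replace its non-leading coefficients by Laurent approximations as above. Substituting $T$ for $e^w$ and $h$ for $Y$ gives a function $f\in\mathbb C[\mathcal X][T_1^{-1},\dots,T_d^{-1}]$. By (1), for large $n$,
$$|f(\chi_n)|\le Ne^{(NK_0-R)t_n},\qquad |f(\chi'_n)|\ge e^{-NK_0t'_n}-Ne^{(NK_0-R)t'_n}.$$
The second inequality shows that $f\ne0$. Lemma 2(b), applied to the numerator and denominator of $f$, says that $f$ has the same exponential growth rate along both sequences. This is impossible, because $NK_0-R<-NK_0$.

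Applying this to subsequences, we see that all sequences converging to $\lambda$ eventually use branches in a single orbit. Let $\Psi$ be one branch in that orbit. After translating $w_n$ by an element of $2\pi i\mathbb Z^d$, we have $\chi_n=\Psi(w_n)$. Since $\Psi$ is periodic under a sublattice of finite index, we may take $\mathrm{Im}\,w_n$ bounded. Then $w_n/t_n\to\ell$. ∎

## 5. From asymptotics to exact monodromy

Let $\gamma$ be a smooth closed curve that avoids the zeros of $q_0\in\mathcal Q$ and is transverse to its vertical foliation. We call $\gamma$ *transverse for $q_0$*. It remains transverse for $q$ near $q_0$. Choose the branch of $\sqrt q$ along $\gamma$ with $\mathrm{Re}\sqrt q(\dot\gamma)>0$, and put
$$Z_\gamma(q)=\int_\gamma\sqrt q .$$
This is half the period of an integral anti-invariant cycle, namely the difference of the two lifts of $\gamma$. A transverse closed curve minimizes transverse measure in its homotopy class, since its lift to the universal cover meets each leaf at most once. Thus
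$$\mathrm{Re}\,Z_\gamma(q)=i(\Lambda(q),\gamma).\tag{2}$$

**Lemma 4.** *There is a dense set of $q_0\in\mathcal Q$ with the following properties.*

1. *$\Lambda(q_0)$ is strict.*
2. *Every simple closed curve is homotopic to a curve transverse for $q_0$.*
3. *There are simple closed curves $\gamma_1,\dots,\gamma_d$ such that $Z=(Z_{\gamma_j})_j$ is a holomorphic coordinate system at $q_0$, and the entries of $\mathrm{Re}\,Z(q_0)$ are linearly independent over $\mathbb Q$.*

*Proof.* By Lemma 2(a), (F3) and Baire's theorem, a dense set of $q_0$ satisfy property 1 and have period coordinates with rationally independent real parts. Such a $q_0$ has no vertical saddle connection and no closed vertical leaf. Either would give an integral anti-invariant cycle with nonzero, purely imaginary period.

The flat geodesic representing a simple closed curve is therefore transverse away from the zeros. At a zero, the three vertical rays cut a neighbourhood into three sectors of angle $\pi$. The geodesic makes an angle of at least $\pi$ on each side, so it enters and leaves through different sectors. Any two of the sectors share a vertical ray. Push the corner across that ray and smooth it, keeping $\mathrm{Re}\int\sqrt{q_0}$ monotone with nonzero derivative. This proves property 2.

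By (2), near $q_0$ the vector $(i(\Lambda(q),c))_{c\in\mathcal C_0}$ is a rational linear function of the real parts of the period coordinates. Since $\Lambda$ is open, the image of this linear function contains a continuous injective image of an open subset of $\mathcal{MF}\cong\mathbb R^d$. By invariance of domain its rank is $d$. Choosing $d$ independent components gives property 3. ∎

**Definition.** A *semiclassical family* consists of a ball $B\subset\mathcal Q$ and holomorphic maps $F_t:B\to\mathcal X$, defined for all large real $t$, with the following property. Whenever $\gamma$ is transverse for $q_0\in B$,
$$t^{-1}\log|\mathrm{tr}_\gamma F_t(q)|\longrightarrow\mathrm{Re}\,Z_\gamma(q)\qquad(t\to\infty)\tag{3}$$
uniformly for $q$ in a neighbourhood of $q_0$.

**Proposition 5.** *Let $(F_t)$ be a semiclassical family and let $\chi\in\mathcal X$ be non-elementary. Then $F_t(q)=\chi\circ\varphi$ for some $t$, some $q\in B$ and some $\varphi\in\mathrm{Mod}$.*

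*Proof.* Choose $q_0\in B$ and curves $\gamma_j$ as in Lemma 4. Put $\lambda=\Lambda(q_0)$ and $\ell=\mathrm{Re}\,Z(q_0)$. By Lemma 1, some sequence $\chi\circ\varphi_n$ converges to $\lambda$ at a scale $t_n$. By (2) and (3), $F_{t_n}(q_0)$ also converges to $\lambda$ at scale $t_n$. Proposition 3 gives, for large $n$,
$$\chi\circ\varphi_n=\Psi(w_n),\qquad F_{t_n}(q_0)=\Psi(w_n'),\qquad w_n/t_n\to\ell,\qquad w_n'/t_n\to\ell .$$

Take a small ball $B_0$ about $q_0$ on which (3) is uniform for $\gamma_1,\dots,\gamma_d$ and $|\mathrm{Re}\,Z-\ell|<\delta/2$. For large $n$, the components of $T\circ F_{t_n}$ do not vanish on $B_0$. Let $L_n:B_0\to\mathbb C^d$ be their holomorphic logarithm with $L_n(q_0)=w_n'$. By (3), $L_n$ takes values in $\Omega$ for large $n$. Uniqueness of lifts through the covering $T$ gives $F_{t_n}=\Psi\circ L_n$ on $B_0$.

The holomorphic maps $(L_n-w_n)/t_n$ tend to $0$ at $q_0$, and their real parts converge uniformly to $\mathrm{Re}(Z-Z(q_0))$. Therefore
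$$(L_n-w_n)/t_n\longrightarrow Z-Z(q_0)$$
locally uniformly on $B_0$. The limit has a nondegenerate zero at $q_0$. So for large $n$ there is $q_n\in B_0$ with $L_n(q_n)=w_n$. Then $F_{t_n}(q_n)=\Psi(w_n)=\chi\circ\varphi_n$. ∎

## 6. Construction of semiclassical families

**Proposition 6.** *Under the hypothesis of Theorem A, every nonempty open subset of $U$ contains the projection of a ball $B\subset\mathcal Q$ with the following property. For large $t$ there are connections $\nabla_{t,q}$ on $\mathbb P(E_{u(q)})$, holomorphic in $q\in B$, whose monodromies satisfy (3). Here $u(q)$ is the surface underlying $q$.*

Only absolute values of traces occur in (3), so it makes sense for projective monodromy. In the proof we may replace $U$ by smaller nonempty open balls, and we may tensor $\mathcal E$ with a line bundle.

In a local frame of $E$, a connection on $\mathbb P(E)$ is a traceless matrix $A$ of holomorphic one-forms. Its horizontal sections are the lines spanned by solutions of $dy=Ay$. A change of coordinates $y\mapsto Gy$ replaces $A$ by the traceless part of $GAG^{-1}+dG\,G^{-1}$. The connections, if there are any, form an affine space over $H^0(K\otimes\mathrm{ad}\,E)$, where $\mathrm{ad}\,E$ is the bundle of traceless endomorphisms. By Riemann–Roch its dimension is
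$$n=3g-3+h^0(\mathrm{ad}\,E).$$

### 6.1. Preparations

Shrink $U$ so that $n$ is constant. The obstruction to a relative connection, the Atiyah class [At], is then a holomorphic section of the vector bundle with fibres $H^1(K\otimes\mathrm{ad}\,E_u)$. It vanishes on a dense set, hence everywhere. So the connections form a holomorphic affine bundle $\mathcal A\cong U\times\mathbb C^n$. Irreducibility is an open condition. After shrinking again, every fibre $\mathcal A_u$ contains an irreducible connection.

Twist $\mathcal E$ by a multiple of a section of the universal curve, so that $\deg E_u>6g-4$. We will use the following observation.

> $(\ast)$ If $\deg E'>6g-4$ and $\mathbb P(E')$ has a connection, then $H^1(E')=0$ and $E'$ is globally generated.

To see this, let $L\subset E'$ be a line subbundle with quotient $M$. If the second fundamental form $L\to M\otimes K$ is nonzero, then $\deg L-\deg M\le2g-2$. If it is zero, then $\mathrm{Hom}(L,M)$ inherits a connection and has degree zero. In both cases $\deg M>2g-1$. So there is no nonzero map $E'\to K(p)$, and $H^1(E'(-p))=0$ for every point $p$. This proves $(\ast)$.

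After shrinking $U$, choose sections $e_1,e_2$ of $\mathcal E$ that are generically independent on each fibre. Choose also a meromorphic function $x$ on the universal curve that restricts to a non-constant meromorphic function on each fibre. A prime denotes $d/dx$ along the fibres. In the meromorphic frame $(e_1,e_2)$, a connection has the form
$$y'=\begin{pmatrix}a&b\\c&-a\end{pmatrix}y,$$
where $a,b,c$ are affine-linear in the coordinates of $\mathbb C^n$. If $c\not\equiv0$, put
$$\beta=a+\frac{c'}{2c},\qquad V=bc+\beta^2-\beta'.$$
The ratio $\zeta=y_1/y_2$ satisfies $\zeta'=b+2a\zeta-c\zeta^2$. Hence $(c\zeta-\beta)'=V-(c\zeta-\beta)^2$. So, for any constant $\hbar\ne0$, the change of coordinates
$$G_\hbar=\begin{pmatrix}\hbar c&-\hbar\beta\\0&1\end{pmatrix}\quad\text{gives the connection matrix}\quad\hbar^{-1}\begin{pmatrix}0&\hbar^2V\\1&0\end{pmatrix}dx.\tag{4}$$

Let $\mathcal A^\circ\subset\mathcal A$ be the set where $c\not\equiv0$ and $V\not\equiv0$. It contains every irreducible connection, since either identity would give a horizontal section of $\mathbb P(E_u)$.

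### 6.2. A compactification

Both $c^2$ and $c^2V$ are polynomial in the coordinates of $\mathbb C^n$. They take values in the vector bundle $W$ over $U$ with fibres $H^0(X_u,\mathcal O(\Theta_u))$, for a sufficiently large effective relative divisor $\Theta$. We take $\Theta$ to contain the zeros and poles of $dx$ and the zeros of $e_1\wedge e_2$.

Apply Hironaka's resolution of indeterminacy, shrinking $U$ if necessary. We obtain a composition of blow-ups $\mathcal Y\to U\times\mathbb P^n$, with $\mathcal Y$ smooth, which is an isomorphism over $\mathcal A^\circ$ and on which the three maps
$$[c^2]\in\mathbb P(W),\qquad[c^2V]\in\mathbb P(W),\qquad[c^2:c^2V]\in\mathbb P(W\oplus W)$$
are holomorphic. By Sard's theorem and properness, we may assume that $\mathcal Y\to U$ is a submersion. Each fibre $\mathcal Y_u$ is then a smooth connected projective variety containing $\mathcal A_u^\circ$ as a dense Zariski open set.

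Locally on $\mathcal Y$ we can now write
$$V=\tau^{-1}V_0,\qquad V_0=C_1/C_2.\tag{5}$$
Here $C_1$ and $C_2$ are nowhere zero holomorphic $W$-valued functions representing $[c^2V]$ and $[c^2]$, and $\tau$ is a holomorphic map to $\mathbb P^1$. The function $\tau$ is determined up to a unit, and it is finite and nonzero on $\mathcal A^\circ$. Its zeros define an effective divisor $D$ on $\mathcal Y$, along which $V$ blows up. We will show that the leading coefficient of $V$ along $D$ takes all values in $\mathbb PH^0(X_u,K^2)$.

In §§6.3–6.4 we fix $u$ and write $X=X_u$ and $E=E_u$.

### 6.3. Polynomial invariants of connections

The following is a simple form of Simpson's construction of moduli spaces [Si1].

Fix $p\in X$, a local coordinate $z$ centred at $p$, and a local generator of $\det E$. Choose $m$ so large that no nonzero global section of $\det E$, $K\otimes\det E$ or $K\otimes\mathrm{ad}\,E$ vanishes to order at least $m-1$ at $p$.

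For $\nabla\in\mathcal A_u$ there is a frame of $E$ near $p$, of determinant one, in which the matrix of $\nabla$ is zero. Call it a *flat frame*. It is unique up to $\mathrm{SL}_2(\mathbb C)$, and we normalize it by fixing its value at $p$. Taylor expansion in this frame defines a linear map
$$j_\nabla:H=H^0(X,E)\longrightarrow J=\mathbb C^2\otimes\mathbb C[z]/(z^m),$$
which depends polynomially on $\nabla$. Fix a basis $\sigma_1,\dots,\sigma_N$ of $H$, and put
$$\omega(\nabla)=j_\nabla\sigma_1\wedge\dots\wedge j_\nabla\sigma_N\in\textstyle\bigwedge^NJ.$$
Let $\mathcal I\subset\mathbb C[\mathcal A_u]$ be the algebra of functions $I\circ\omega$, where $I$ is an $\mathrm{SL}_2(\mathbb C)$-invariant polynomial on $\bigwedge^NJ$.

**Lemma 7.** *$\mathcal I$ contains $3g-3$ algebraically independent functions.*

*Proof.* Let $\nabla$ be irreducible and $0\ne\sigma\in H$. The Wronskian $\sigma\wedge\nabla\sigma$ is a well-defined section of $K\otimes\det E$, and it is nonzero by irreducibility. If $j_\nabla\sigma$ lay in $L\otimes\mathbb C[z]/(z^m)$ for a line $L\subset\mathbb C^2$, the Wronskian would vanish to order at least $m-1$. So this never happens.

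Consequently, for every nontrivial one-parameter subgroup $\mathbb C^*\to\mathrm{SL}_2(\mathbb C)$, the space $H$ maps injectively to each of the two weight spaces of $J$. Thus $\omega(\nabla)$ has nonzero components of both positive and negative weight. By the Hilbert–Mumford criterion it is stable, so invariant polynomials separate its orbit from every other orbit.

Suppose that all functions in $\mathcal I$ agree at $\nabla$ and $\nabla'$. After changing the flat frame of $\nabla'$, we have $\omega(\nabla')=\omega(\nabla)\neq0$. Hence $j_{\nabla'}\circ\vartheta=j_\nabla$ for some $\vartheta\in\mathrm{GL}(H)$. For $\sigma,\sigma'\in H$, the sections $\sigma\wedge\sigma'$ and $\vartheta\sigma\wedge\vartheta\sigma'$ of $\det E$ agree modulo $z^m$, so they are equal.

Since $E$ is globally generated, $\sigma$ vanishes at a point exactly when all the $\sigma\wedge\sigma'$ vanish there. So $\vartheta$ preserves the kernel of evaluation at each point, and it comes from an automorphism of $E$ of determinant one. This automorphism matches the two flat frames modulo $z^m$. It therefore carries $\nabla$ to a connection whose difference from $\nabla'$ vanishes to order at least $m-1$, and so it carries $\nabla$ to $\nabla'$.

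Thus the fibre through $\nabla$ of the morphism $\mathcal A_u\to(\bigwedge^NJ)/\!\!/\,\mathrm{SL}_2(\mathbb C)$ has dimension at most $h^0(\mathrm{ad}\,E)$. The image has dimension at least $n-h^0(\mathrm{ad}\,E)=3g-3$. ∎

### 6.4. Behaviour at the boundary

Part (a) of the next lemma is an extension argument of the kind used for $\lambda$-connections in [Si2]. Part (b) is related to Simpson's closedness conjecture, treated in [DS] and [Hu]. The latter also uses the determinant of cohomology. We give direct proofs.

**Lemma 8.** *(a) At every point of $D_u$, the differential $V_0\,dx^2$ is a nonzero holomorphic quadratic differential on $X$.*

*(b) Every $f\in\mathcal I$ is regular on $\mathcal Y_u\setminus D_u$.*

*Proof.* Let $y_0\in\mathcal Y_u$. Take any holomorphic arc $\mathbb D\to\mathcal Y_u$ sending $0$ to $y_0$ and each $s\ne0$ to a connection $\nabla(s)\in\mathcal A_u^\circ$. This family of connections is meromorphic at $s=0$. Replace $s$ by $s^4$, and write $X_0=X\times\{0\}$.

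If $y_0\in D_u$, let $2\kappa>0$ be the order of vanishing of $\tau$ along the arc. Otherwise put $\kappa=0$. In both cases $s^{2\kappa}V$ has no pole along $X_0$. When $\kappa>0$, its restriction to $X_0$ is a nonzero constant multiple of $V_0(y_0)$.

**Extending the bundle.** Take $\hbar=s^\kappa$ in (4). The order of $\det G_\hbar$ along $X_0$ is even. Multiply $G_\hbar$ by a power of $s$ to get a matrix $G$ whose determinant has order zero along $X_0$.

Let $\mathcal E'$ be the sheaf on $X\times\mathbb D$ of sections $y$ of $\mathrm{pr}_1^*E$, with poles allowed along $X_0$, such that $Gy$ has no pole along $X_0$. The pole order of such $y$ is bounded. After clearing denominators, $\mathcal E'$ is locally the kernel of a map of coherent sheaves, so it is coherent. It is torsion-free and its sections extend across isolated points, so it is reflexive. A reflexive sheaf on a smooth surface is locally free.

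The bundle $\mathcal E'$ equals $\mathrm{pr}_1^*E$ away from $X_0$, and it is trivialized by $G$ at general points of $X_0$. By the normalization of $G$, we have $\det\mathcal E'=\mathrm{pr}_1^*\det E$.

Let $A$ be the matrix of $\nabla(s)$ in a local holomorphic frame of $\mathcal E'$. Then $s^\kappa A$ is holomorphic away from $X_0$. By (4) it is holomorphic at general points of $X_0$. By Hartogs' theorem it is holomorphic everywhere.

**Proof of (a).** If $\kappa>0$, the derivative term in a change of frame contributes nothing to $s^\kappa A$ at $s=0$. So $s^\kappa A|_{X_0}$ is a holomorphic section of $K\otimes\mathrm{ad}(\mathcal E'|_{X_0})$. By (4) its determinant is $-(s^{2\kappa}V)|_{X_0}\,dx^2$. This proves (a).

**Proof of (b).** Now $\kappa=0$, so $\nabla(s)$ extends to a holomorphic relative connection on $\mathbb P(\mathcal E')$ over $\mathbb D$. Glue $\mathcal E'$ to the product bundle $\mathrm{pr}_1^*E$ over $X\times(\mathbb P^1\setminus\{0\})$. This gives a bundle $\mathcal F$ on $X\times\mathbb P^1$ with $\det\mathcal F=\mathrm{pr}_1^*\det E$.

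We claim that $c_2(\mathcal F)=0$. Fix a small $r>0$. Using partitions of unity, choose a smooth connection on $\mathbb P(\mathcal F)$, compatible with the holomorphic structure, such that:

- its component along $X$ is $\nabla(s)$ for $|s|<2r$;
- its component along $\mathbb P^1$ is the product connection for $|s|>r$.

The two components can be chosen independently. In a holomorphic frame the connection form is $A_z\,dz+A_s\,ds$. Its curvature has no $(0,2)$-part, so the Chern–Weil form of $c_1^2-4c_2$ is a constant multiple of
$$\mathrm{tr}\big(\bar\partial A_z\wedge dz\wedge\bar\partial A_s\wedge ds\big).$$
We have $\bar\partial A_z=0$ for $|s|<2r$ and $\bar\partial A_s=0$ for $|s|>r$. So this form vanishes identically. Since $c_1(\mathcal F)$ is pulled back from $X$, we have $c_1^2=0$, and the claim follows.

By $(\ast)$, $H^1$ of $\mathcal F$ vanishes on every $X\times\{s\}$, including $X_0$. So $\mathcal H=\mathrm{pr}_{2*}\mathcal F$ is a vector bundle of rank $N$ on $\mathbb P^1$. By Grothendieck–Riemann–Roch,
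$$\deg\mathcal H=\tfrac12c_1^2-c_2-\tfrac12c_1\cdot\mathrm{pr}_1^*K=0.$$
The meromorphic section $\sigma_1\wedge\dots\wedge\sigma_N$ of $\det\mathcal H$ has no zero or pole away from $s=0$. As the degree is zero, it has none at $s=0$ either.

Near $(p,0)$ choose a frame of $\mathcal E'$, holomorphic in $(z,s)$, that is a flat frame for each $\nabla(s)$. Taylor expansion in this frame is a holomorphic bundle map $\mathcal H\to J\otimes\mathcal O$ near $s=0$. The image of $\sigma_1\wedge\dots\wedge\sigma_N$ in $\bigwedge^NJ$ is therefore holomorphic at $s=0$. For $s\ne0$ this image lies in the $\mathrm{SL}_2(\mathbb C)$-orbit of $\omega(\nabla(s))$. Hence $f(\nabla(s))$ is bounded as $s\to0$.

This holds for all such arcs through all $y_0\notin D_u$. So the polar divisor of the rational function $f$ is supported in $D_u$. ∎

### 6.5. All quadratic differentials occur

Let $\mathbb PQ\to U$ be the projective bundle with fibres $\mathbb PH^0(X_u,K^2)\cong\mathbb P^{3g-4}$. Lemma 8(a) gives a map
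$$\Phi=[V_0\,dx^2]:D_{\rm red}\longrightarrow\mathbb PQ.$$
It is holomorphic, because $V_0\,dx^2$ is the unique solution $q$ of the linear equation $C_2q=C_1dx^2$, whose coefficients are holomorphic. The local functions $V_0=\tau V$ transform as a section of $\mathcal O(D)$. Therefore
$$\Phi^*\mathcal O(1)\cong\mathcal O(D)|_{D_{\rm red}}.\tag{6}$$

**Lemma 9.** *$\Phi$ is surjective.*

*Proof.* Fix $u$. By Lemmas 7 and 8(b), there are $3g-3$ algebraically independent rational functions on $\mathcal Y_u$ with poles only in $D_u$. In particular $D_u\ne\emptyset$. Counting monomials in these functions gives, for some $c_0>0$ and all large $k$,
$$h^0(\mathcal Y_u,\mathcal O(kD_u))\ge c_0k^{3g-3}.$$

Let $e=\dim\Phi(D_u)$. The sheaf $\mathcal O_{D_u}$ has a finite filtration whose quotients are line bundles $\mathcal L_j$ on reduced components of $D_u$. By (6) and the projection formula,
$$h^0(\mathcal O_{D_u}(kD_u))\le\sum_jh^0\big((\Phi_*\mathcal L_j)(k)\big)=O(k^e).$$
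Summing over the exact sequences
$$0\to\mathcal O((k-1)D_u)\to\mathcal O(kD_u)\to\mathcal O_{D_u}(kD_u)\to0$$
gives $h^0(\mathcal Y_u,\mathcal O(kD_u))=O(k^{e+1})$. Hence $e\ge3g-4$, and the closed subvariety $\Phi(D_u)$ is all of $\mathbb P^{3g-4}$. ∎

### 6.6. Proof of Proposition 6

By Lemma 9 and Sard's theorem, $\Phi$ is generically a submersion on some component of $D_{\rm red}$. Choose a general point $y_0$ of that component. Then $\Phi$ is a submersion at $y_0$, the differential $\Phi(y_0)$ has simple zeros, and near $y_0$ the set $\mathcal Y\setminus\mathcal A^\circ$ is the smooth hypersurface $D_{\rm red}$.

Since $D_{\rm red}\to U$ is a submersion at $y_0$, we can identify a neighbourhood of $y_0$ with an open set of pairs $(y,s)\in D_{\rm red}\times\mathbb D$, compatibly with the projection to $U$. After absorbing a unit into $C_1$, we have $\tau=s^k$ for some $k\ge1$.

A local section of $\Phi$ gives a ball $B\subset\mathcal Q$, a map $y:B\to D_{\rm red}$ and a nowhere zero function $\eta$, both holomorphic near $\overline B$, such that
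$$q=\eta(q)\,V_0(y(q),0)\,dx^2.$$
Fix a holomorphic $k$th root of $\eta$. For large $t$, define $\nabla_{t,q}$ to be the point
$$\big(y(q),\ (t^2\eta(q))^{-1/k}\big)\in\mathcal A^\circ_{u(q)}.$$
By (5), its potential satisfies $t^{-2}V\,dx^2\to q$. The convergence is locally uniform in $q$ and on the curve, away from $\Theta$ and the zeros of $C_2(y(q),0)$.

It remains to check (3), which is a standard WKB estimate; compare [BDHH1, Appendix] and [LM, §4]. Let $\gamma$ be transverse for $q_0\in B$. Perturb it to avoid the finitely many points just excluded, and move it to nearby surfaces using the coordinate $x$. All estimates below are uniform for $q$ near $q_0$.

Along $\gamma$, the change of coordinates (4) with $\hbar=1/t$ is single-valued and invertible. Parametrize $\gamma$ by $\theta\in\mathbb R/\mathbb Z$ and put $\mu=\sqrt q(\dot\gamma)$, so that $\mathrm{Re}\,\mu\ge\mu_0>0$. In the periodic basis $(\pm\sqrt q/dx,\,1)$, the traceless system (4) becomes
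$$\frac{dv}{d\theta}=t\left[\begin{pmatrix}\mu&0\\0&-\mu\end{pmatrix}+o(1)\right]v.$$
On the disc $|\zeta|\le1$, the ratio $\zeta=v_2/v_1$ satisfies $d\zeta/d\theta=t(-2\mu\zeta+o(1))$. For large $t$ this disc is forward invariant, so the return map has a fixed point in it. Along the corresponding solution,
$$\frac{d\log v_1}{d\theta}=t(\mu+o(1)).$$
The monodromy thus has an eigenvalue of modulus $\exp\big(t(\mathrm{Re}\,Z_\gamma(q)+o(1))\big)$. Its determinant is one and $\mathrm{Re}\,Z_\gamma\ge\mu_0$, so (3) follows. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** Apply Proposition 6 over an arbitrary nonempty open subset of $U$. Since $B$ is simply connected, the monodromies of $\nabla_{t,q}$ along standard generators of $\pi$ lift holomorphically to $\mathrm{SL}_2(\mathbb C)$. They define a semiclassical family $F_t:B\to\mathcal X^\varepsilon$, with $\varepsilon=(-1)^{\deg E_u}$.

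Lift $\rho$ to $\chi\in\mathcal X^\varepsilon$. Proposition 5 gives $F_t(q)=\chi\circ\varphi$ for some $t,q,\varphi$. Since $\chi$ is irreducible, the monodromy of $\nabla_{t,q}$ is conjugate to $\rho\circ\varphi$.

If the original bundle $\mathcal E$ has trivial determinant, each $\nabla_{t,q}$ lifts uniquely to an $\mathrm{SL}_2(\mathbb C)$-connection on it. Define $F_t$ by the characters of these connections and argue in the same way. ∎

**Proof of Theorem B.** A line subbundle preserved by a connection has degree zero, and a degree-zero line subbundle of $\mathcal O^2$ is constant. So every invariant line subbundle of a system is constant.

In particular, the system with matrix $\left(\begin{smallmatrix}0&\omega_1\\\omega_2&0\end{smallmatrix}\right)$ is irreducible when $\omega_1,\omega_2$ are linearly independent. Theorem A therefore applies to the trivial bundle over $\mathcal T$. After a change of marking, it realizes every non-elementary $\rho$ on a dense subset of $\mathcal M_g$.

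An irreducible elementary representation either is unitary or exchanges two lines. Suppose it is the monodromy of a system.

- In the unitary case, the squared norm of any constant section in the flat metric is subharmonic, hence constant. The section is then parallel, so the monodromy is trivial.
- In the other case, the two lines define invariant subbundles on an unramified double cover. These are constant, so they descend, and the monodromy is reducible.

Both cases contradict irreducibility.

A reducible system is triangular in a constant basis. Its character is $\xi\oplus\xi^{-1}$, where $\xi(\gamma)=\exp\int_\gamma\omega$ for a holomorphic form $\omega$. If $\xi$ is unitary, the periods of $\omega$ are purely imaginary, so $\omega=0$ and $\xi$ is trivial.

Conversely, write a non-unitary $\xi$ as $\exp(a+ib)$, with $a,b\in H^1(S,\mathbb R)$ and $a\ne0$. Consider the set of $b'$ such that $a+ib'$ is the class of a holomorphic form for some complex structure. It is nonempty by Hodge theory, and open by period coordinates for abelian differentials. It is invariant under positive scaling, by stretching the translation surface vertically. So it contains arbitrarily large balls, and it meets $b+2\pi H^1(S,\mathbb Z)$. This gives a diagonal system with character $\xi\oplus\xi^{-1}$. ∎

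**Proof of Corollary C.** As Ghys observed, if a system on $X$ has monodromy $\rho:\pi\to\Gamma$, then a fundamental solution descends to a holomorphic map $f:X\to M$ inducing $\rho$ on fundamental groups.

(1) The group $\pi$ surjects onto a free group of rank two, and $\Gamma$ has a two-generator non-elementary subgroup. So there is a non-elementary $\rho:\pi\to\Gamma$, and Theorem B gives such maps $f$ for a dense set of $X\in\mathcal M_g$.

Each $f$ factors through the normalization $X'$ of its image. The genus $g'$ of $X'$ is at least two, since $\rho$ has non-abelian image. By Riemann–Hurwitz there are finitely many types of covers $X\to X'$ of degree greater than one. A type with total ramification $b$ gives an algebraic family of dimension at most $3g'-3+b<3g-3$. After discarding this nowhere dense set of $X$, the map $f$ is birational onto its image.

(2) Since $\pi_2(M)=0$, homotopy classes of maps $S\to M$ correspond to conjugacy classes of homomorphisms $\pi\to\Gamma$. An elementary subgroup of a torsion-free cocompact lattice is trivial or generated by one loxodromic element. So each homomorphism is non-elementary, trivial, or diagonalizable and non-unitary. All of these were realized in the proof of Theorem B. ∎

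**Proof of Corollary D.** By the Narasimhan–Seshadri theorem, a stable bundle with trivial determinant on $X_{u_0}$ is $E_\sigma(u_0)$ for an irreducible $\sigma:\pi\to\mathrm{SU}(2)$, and all the bundles $E_\sigma(u)$ are stable. Apply Theorem A to this family. It gives $u_n\to u_0$ and $\varphi_n\in\mathrm{Mod}$ with $E_{\rho\circ\varphi_n}(u_n)\cong E_\sigma(u_n)$. Now forget the markings. ∎

**Projective structures.** Over a small ball $U\subset\mathcal T$, let $P_u$ be either the empty divisor or a point of $X_u$ depending holomorphically on $u$. Since $h^1(K(-P_u))=1$, there is a holomorphic family of non-split extensions
$$0\to K(-P_u)\to E_u\to\mathcal O\to0.$$
The subbundle is destabilizing and the extension does not split, so $E_u$ is indecomposable. Its traceless endomorphisms are therefore nilpotent. They pair trivially with the Atiyah class [At], so $\mathbb P(E_u)$ has connections. All of them are irreducible, because $E_u$ has no line subbundle of degree $\frac12\deg E_u$.

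For any such connection, the second fundamental form of $K(-P_u)$ is a nonzero section of $\mathcal O(P_u)$, so its divisor is $P_u$. The subbundle thus defines a projective structure with branching divisor exactly $P_u$.

Theorem A now gives both existence statements of [GKM], using only their pants decomposition (F1), together with the density theorem of [BG]. For non-liftable representations it also gives density in $\mathcal M_g$, with the branch point on any prescribed local section of the universal curve.
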